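\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\zz}{{\bf Z}}
\newcommand{\qq}{{\bf Q}}
\newcommand{\cc}{{\bf C}}
\newcommand{\af}{{\bf A}}
\newcommand{\pp}{{\bf P}}
\newcommand{\gm}{{\bf G}_m}
\newcommand{\oo}{\otimes}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}

\begin{center}
{\Large\bf On the norm residue theorem for varieties}\\
\vskip 3mm
Claude. Autonomous unpublished manuscript
\end{center}
\tableofcontents

\section{Introduction}

Milnor \cite{Mi1} asked in 1970 whether the Galois cohomology of a field with coefficients $\zz/2$ is described by symbols. Bloch and Kato posed the question for other coefficients, and Beilinson and Lichtenbaum recast it as a form of Hilbert's Theorem 90 in higher weight. Voevodsky answered it for $l=2$ in \cite{V1} and, using the work of Rost, for all $l$ in \cite{V2}.

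Throughout the paper $k$ is a field, $l$ is a prime invertible in $k$, $m$ is a power of $l$, and $n\ge1$.

\begin{theorem}[Voevodsky, Rost]\label{RV}
The group ${\bf H}^{n+1}_{et}(\Spec k,\zz_{(l)}(n))$ is zero, and the norm residue map $K^M_n(k)/m\to H^n(k,\mu_m^{\oo n})$ is bijective. For $X$ smooth over $k$, the map $H^{n,n}(X,\zz/m)\to H^n_{et}(X,\mu_m^{\oo n})$ is bijective.
\end{theorem}

The heart of this theorem is that the cohomology of a field is generated by products of classes of degree one. The other assertions follow from this by \cite{SV} and \cite{GL}. Our aim is to extend the generation statement from fields to varieties of any dimension, including projective ones.

Products alone do not suffice, as $H^2(\pp^1_\cc,\zz/m)$ shows. The generator of this group is, however, the transfer from an elliptic curve of a product of two classes of degree one. This suggests the right notion of a symbol.

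\begin{definition}
A \emph{symbol} on a $k$-scheme $X$ of finite type is a class
$$\tr_f(\chi_1\cup\dots\cup\chi_n)\in H^n_{et}(X,\mu_m^{\oo n}),$$
where $f:Y\to X$ is finite and flat and $\chi_i\in H^1_{et}(Y,\mu_m)$.
\end{definition}

Since $Y$ may be disconnected, the symbols form a subgroup $S^n(X,m)$. For $X=\Spec k$ it is the image of $K^M_n(k)$, because the norm residue map commutes with norms.

Fix an integer $q>1$ whose class generates $(\zz/l)^*$, and let $w(a)$ be the largest power of $l$ dividing $\prod_{j=1}^a(q^j-1)$. Put
$$N_0=1,\qquad N_d=w(6d+4)\,w(d)\quad (d\ge1).$$
The number $N_d$ does not depend on $k$, $m$ or $n$, and it equals $1$ for $l>6d+5$.

\begin{theorem}\label{main}
Let $X$ be a smooth quasi-projective variety of dimension $d$ over $k$. Then for all $m$ and $n$
$$N_d\cdot H^n_{et}(X,\mu_m^{\oo n})\subset S^n(X,m).$$
In particular, if $l>6d+5$ then every class in $H^n_{et}(X,\mu_m^{\oo n})$ is a symbol.
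\end{theorem}

With divisible coefficients the factor $N_d$ can be absorbed. This gives an exact statement at every prime, including $2$.

\begin{theorem}\label{div}
For $X$ as above, every divisible element of $H^n_{et}(X,\qq_l/\zz_l(n))$ is the image of a symbol. If ${\bf H}^{n+1}_{et}(X,\zz_{(l)}(n))$ is torsion free, then every element is the image of a symbol.
\end{theorem}

For example, every class in $H^2(X,\qq_2/\zz_2)$ of a complex K3 surface is the transfer of a product of two classes of \'etale cyclic covers of a finite cover of $X$.

One would like to replace $N_d$ by $1$ in all cases. We show that this is impossible, at every prime.

\begin{theorem}\label{neg}
Let $l$ be any prime.
\begin{enumerate}
\item For $n\ge2$ there is a smooth affine complex variety $X$ of dimension $2l^n+n-1$ with $S^n(X,l)\ne H^n_{et}(X,\mu_l^{\oo n})$.
\item For $n\ge3$ there is a smooth affine complex variety $X$ such that the images of symbols do not generate $H^n_{et}(X,\qq_l/\zz_l(n))$.
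\end{enumerate}
\end{theorem}

Thus generation by symbols holds in all degrees when $d<(l-5)/6$, and it fails in dimension $2l^2+1$. We do not determine the exact threshold, and we do not describe the relations among symbols. Theorem \ref{RV} is an input to our proof.

The extensions of Theorem \ref{RV} known to us are local. Hoobler \cite{Ho} and Kerz \cite{Ke} treat semi-local rings containing a field. L\"uders and Morrow \cite{LM} and Bouis \cite{Bo} treat henselian local rings in mixed characteristic. Kahn \cite{Ka2} proves a Zariski-local $l$-adic statement over finite fields. The sheaf-theoretic forms of Milnor's conjectures are surveyed in \cite{Au}. Closest in spirit is the work of Bogomolov and Tschinkel \cite{BT}, who obtain unramified classes of function fields from quotients of products of projective spaces by finite abelian groups. The formulation of the theorem for fields in terms of transfers goes back to Kahn \cite{Ka1}. For algebraic cycles, analogues of Theorem \ref{main} are the duality theorem of Friedlander and Voevodsky \cite{FV} and the theorem of Koll\'ar and Voisin \cite{KV} that Chow groups are generated by flat push-forwards of products of divisors.

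The proof occupies Sections \ref{s2}--\ref{s6}. In Section \ref{s2} we express a given class as the pull-back of a product of torsor classes along a morphism of motives. We show that this morphism passes through a scheme of dimension at most $2d+1$, which is why $N_d$ does not depend on $n$. In Section \ref{s3} we map that scheme to a smooth variety $W$ which has a projective compactification with small boundary. It remains to represent a morphism $M(X)\to M(W)$ by finite covers of $X$. In Section \ref{s4} we use K-theory to write a multiple of it as a polynomial in Chern classes, and in Section \ref{s5} we realize such polynomials by finite covers which avoid the boundary. Section \ref{s6} assembles these steps and gives some corollaries. Section \ref{s7} proves Theorem \ref{neg} and is independent of Sections \ref{s2}--\ref{s6}. Background on singular schemes and on transfers is collected in two appendices.

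We write $\Lambda=\zz/m$ and $\Lambda(n)=\mu_m^{\oo n}$. Cohomology with these coefficients is \'etale cohomology. In Sections \ref{s2}--\ref{s5} the field $k$ is infinite and perfect, and $X$ is smooth and quasi-projective of dimension $d$.

\section{Classes carried by torsors in small dimension}\label{s2}

Put $G=(\mu_m)^n$. A $G$-torsor $T$ on a scheme defines classes $\chi_1,\dots,\chi_n$ in $H^1(-,\mu_m)$, and we write $\chi(T)=\chi_1\cup\dots\cup\chi_n$.

We work in Voevodsky's category $DM^{eff}_-(k)$. For smooth $V$ one has \cite[Proposition 14.16]{MVW}
\begin{equation}\label{hyper}
\Hom(M(X),M(V))={\bf H}^0_{Zar}(X,C_*\zz_{tr}(V)).
\end{equation}
Denote the right hand side by $[X,V]$. It is defined, and covariant in $V$, for all separated $V$ of finite type. For smooth $V$ an element $\phi\in[X,V]$ induces a map $\phi^*$ on \'etale cohomology.

\begin{lemma}\label{lift}
There is a smooth affine variety $U$ with a $G$-torsor $T$ such that every $\alpha\in H^n(X,\Lambda(n))$ equals $\phi^*\chi(T)$ for some $\phi\in[X,U]$ with $m\phi=0$.
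\end{lemma}

\begin{proof}
Let $U_1=SL_2/\mu_m$, where $\mu_m$ lies in the diagonal torus. Put $U=(U_1)^n$ and $T=(SL_2)^n$. The diagonal torus gives a morphism $i:\gm\cong\gm/\mu_m\to U_1$, along which $SL_2\to U_1$ pulls back to the Kummer torsor.

The composite of $i$ with the $m$-th power map of $\gm$ factors through the diagonal embedding $\gm\to SL_2$. This embedding is a product of elementary matrices, so it is $\af^1$-homotopic to a constant map. Since the $m$-th power map acts by $m$ on the summand $\zz(1)[1]$ of $M(\gm)$, the restriction of $M(i)$ to this summand is killed by $m$. Its $n$-th tensor power $\zz(n)[n]\to M(U)$ therefore extends to a morphism
$$e:\zz/m(n)[n]\to M(U).$$

By Theorem \ref{RV} we may regard $\chi(T)$ and $\alpha$ as morphisms from $M(U)$ and $M(X)$ to $\zz/m(n)[n]$. The restriction of $\chi(T)\circ e$ to $\zz(n)[n]$ is reduction modulo $m$, up to sign. As $\Hom(\zz(n)[1],\zz/m(n))=0$, we get $\chi(T)\circ e=\pm\mathrm{id}$. Take $\phi=\pm e\circ\alpha$.
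\end{proof}

\begin{proposition}\label{small}
Let $U$ be smooth and let $\phi\in[X,U]$ be killed by $m$. There is a reduced closed subscheme $Z\subset U$ of dimension at most $2d+1$ such that $\phi$ comes from an element of $[X,Z]$ killed by $m$.
\end{proposition}

\begin{proof}
Consider $C_*=C_*\zz_{tr}(U)$ as a complex of sheaves on $X_{Zar}$. Let $C'_*$ be the filtered union of the subcomplexes $C_*\zz_{tr}(Z)$ with $\dim Z\le 2d+1$. For $X'$ open in $X$, a finite correspondence from $X'\times\Delta^p$ to $U$ has support of dimension at most $d+p$. Hence $C'_p=C_p$ for $p\le d+1$.

The space $X_{Zar}$ has cohomological dimension at most $d$, so ${\bf H}^i(X,C_*/C'_*)=0$ for $i\ge-1$. Hypercohomology on a noetherian space of finite dimension commutes with filtered colimits. Therefore $[X,U]=\varinjlim_Z[X,Z]$, and both $\phi$ and the relation $m\phi=0$ are defined at a finite stage.
\end{proof}

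\section{Projective models with small boundary}\label{s3}

The purpose of this section is to extend a torsor from an affine scheme to a smooth variety which is close to being projective.

\begin{proposition}\label{model}
Let $Z$ be a nonempty reduced affine scheme of finite type and of dimension at most $a$, with a $G$-torsor $T$. There exist
\begin{enumerate}
\item a projective scheme $\overline W$ and a closed subset $B$ with $\dim B<a$, such that $W=\overline W-B$ is smooth of pure dimension $3a+1$;
\item a $G$-torsor on $W$ and a morphism $Z\to W$ along which it pulls back to $T$.
\end{enumerate}
\end{proposition}

We first bound the dimension of the tangent spaces of $Z$.

\begin{lemma}\label{proj}
An affine scheme $Z$ of finite type and of dimension at most $a$ admits a finite universal homeomorphism onto a closed subscheme of $\af^{2a+1}$.
\end{lemma}

\begin{proof}
Embed $Z$ in $\af^M$ with $M>2a+1$. The directions of the secant lines of $Z$ form a constructible subset of $\pp^{M-1}$ of dimension at most $2a$. The projectivized kernel of a general linear map $\af^M\to\af^{2a+1}$ misses this subset and the points at infinity of $Z$. Such a map is finite on $Z$ and injective on geometric points.
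\end{proof}

The rest of the argument combines the construction of Godeaux and Serre with the dimension count of Altman and Kleiman \cite{AK}.

\begin{proof}[Proof of Proposition \ref{model}]
\'Etale torsors descend along finite universal homeomorphisms \cite[VIII, 1.1]{SGA4}. By Lemma \ref{proj} we may therefore assume that $Z\subset\af^{2a+1}$. Put $c=3a+1$.

Choose an equivariant closed embedding of $T$ in a linear representation $R$ of $G$. After adding $c+1$ copies of the regular representation to $R$, the non-free locus of the action on $\pp(R\oplus k)$ has codimension greater than $c$. Let $\Omega=\pp(R\oplus k)/G$, and let $\Omega^\circ$ be the image of the free locus. Then $\Omega$ is projective, and $\Omega^\circ$ is smooth and carries a $G$-torsor. The scheme $Z=T/G$ is locally closed in $\Omega^\circ$, and this torsor restricts to $T$ on it.

Let $\overline Z$ be the closure of $Z$ in $\Omega$, let ${\cal I}$ be its ideal, and put $B=\overline Z-Z$. Thus $\dim B<a$. Fix a very ample ${\cal O}(1)$ on $\Omega$ and an integer $\nu$ such that ${\cal I}(\nu-1)$ is globally generated. Put $s=\dim\Omega-c$, and let $\overline W$ be the zero scheme of $s$ general sections of ${\cal I}(\nu)$.

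The sections of ${\cal I}(\nu)$ embed $\Omega-\overline Z$ in a projective space, and $\Omega-\Omega^\circ$ has dimension less than $s$. By Bertini's theorem $\overline W-\overline Z$ lies in $\Omega^\circ$ and is smooth of pure dimension $c$.

At a point $z\in Z(\bar k)$ the differentials of the sections of ${\cal I}(\nu)$ span a vector space of dimension
$$\dim\Omega-\dim T_zZ\ \ge\ s+c-(2a+1)=s+a.$$
In such a space the linearly dependent $s$-tuples have codimension at least $a+1$. Since $\dim Z\le a$, the differentials of $s$ general sections are independent at every point of $Z$. So $\overline W$ is also smooth of dimension $c$ along $Z$. Finally, $Z\subset W\subset\Omega^\circ$.
\end{proof}

\section{Torsion classes and Grassmannians}\label{s4}

Let $\overline W$ be a projective scheme of dimension $c\ge1$, and put $\overline X=X\times\overline W$. We use the groups $E^p(\overline X)$ and $H^{p,i}(\overline X)$ of Appendix \ref{A}; the latter have coefficients in $\zz_{(l)}$.

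\begin{proposition}\label{grass}
Let $\gamma\in H^{2c,c}(\overline X)$ be killed by $m$. There are a product of Grassmannians $Gr$, a morphism of schemes $g:\overline X\to Gr$, and a class $h\in CH^c(Gr)\oo\zz_{(l)}$ such that
$$g^*h=w(c)w(d)\,\gamma.$$
\end{proposition}

We pass between motivic cohomology and K-theory by means of Adams operations, following the method of Soul\'e \cite{So}. Let $F_j=f_jKGL_{(l)}$ be the slice tower of the $l$-local K-theory spectrum in $SH(k)$, and put $H_j=\Sigma^{2j,j}H\zz_{(l)}$. By Levine \cite{Le} there are cofibre sequences
$$F_{j+1}\longrightarrow F_j\stackrel{\epsilon}{\longrightarrow}H_j,$$
and $H\zz$ is the zeroth slice of the sphere spectrum. In particular $\Hom(H_j,H_j)=\zz_{(l)}$.

Let $\psi$ be the stable Adams operation $\psi^q$ on $KGL_{(l)}$, given by $q^{-j}\psi^q$ on the $j$-th space of the spectrum (see \cite[\S5]{Ri}). It acts on the slice tower by functoriality. On $H_j$ it acts by a scalar, and evaluation on $(\pp^1)^{\wedge j}$ shows that this scalar is $q^j$. Hence
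\begin{equation}\label{adams}
\text{the endomorphism $\psi-q^j$ of $F_j$ factors through $F_{j+1}$.}
\end{equation}

\begin{lemma}\label{split}
Let $\iota:F_c\to F_0$ be the canonical map. There are morphisms
$$\theta:F_0\to H_c,\qquad \sigma:H_c\to F_c/F_{c+d+1}$$
with $\theta\iota=w(c)\,\epsilon$ and $\epsilon\sigma=w(d)$.
\end{lemma}

\begin{proof}
By (\ref{adams}) the operator $\prod_{j=0}^{c-1}(\psi-q^j)$ on $F_0$ equals $\iota\pi$ for some $\pi:F_0\to F_c$. Composition with $\iota$ identifies $\Hom(F_c,F_c)$ with $\Hom(F_c,F_0)$, so $\pi\iota$ is the same operator on $F_c$. Thus $\epsilon\pi\iota=\prod_{j=0}^{c-1}(q^c-q^j)\,\epsilon$. This product is $w(c)$ times a unit, and we take for $\theta$ a unit multiple of $\epsilon\pi$.

Again by (\ref{adams}), the operator $\prod_{j=c+1}^{c+d}(\psi-q^j)$ induces a map $F_c\to F_c/F_{c+d+1}$ which vanishes on $F_{c+1}$. It therefore equals $\sigma'\epsilon$ for some $\sigma'$. The scalar $\epsilon\sigma'$ is $\prod_{j=c+1}^{c+d}(q^c-q^j)$, which is $w(d)$ times a unit. We take for $\sigma$ a unit multiple of $\sigma'$.
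\end{proof}

\begin{proof}[Proof of Proposition \ref{grass}]
By Lemma \ref{van}, $F^p_{c+d+1}(\overline X)=0$ for $p\ge0$. So $\sigma\gamma$ lifts uniquely to an element $\zeta\in F^0_c(\overline X)$. It satisfies
$$m\zeta=0,\qquad \theta\iota\zeta=w(c)w(d)\,\gamma.$$

The spectrum $KGL_{(l)}$ is the colimit of its slice tower, and $H^{*,i}(\overline X)=0$ for $i<0$. With (A1) this gives
$$F_0^0(\overline X)=KGL^0_{(l)}(\overline X)=KH_0(\overline X)\oo\zz_{(l)}.$$
Since $m$ is invertible in $k$, the map $K_1(\overline X,\zz/m)\to KH_1(\overline X,\zz/m)$ is bijective by a theorem of Weibel (\cite[Proposition 1.6]{We}, \cite[Theorem 9.5]{TT}). Hence every element of $KH_0(\overline X)$ killed by $m$ comes from $K_0(\overline X)$.

As $\overline X$ is quasi-projective, it follows that $\iota\zeta$ is the image of $[{\cal E}]-[{\cal E}']$ for two vector bundles. We may take them of the same constant rank. Twisted by a large power of an ample line bundle, both are globally generated. So there is a morphism $g$ from $\overline X$ to a product $Gr$ of two Grassmannians and a projective space, and a class $\xi\in K_0(Gr)$, with $\iota\zeta=g^*\xi$. Put $h=\theta(\xi)$.
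\end{proof}

\section{Chern classes and finite covers}\label{s5}

We keep the notation of Section \ref{s4}. Suppose in addition that $B\subset\overline W$ is closed, that $W=\overline W-B$ is smooth of pure dimension $c$, and that
\begin{equation}\label{codim}
c>d+\dim B+1.
\end{equation}

\begin{proposition}\label{move}
Let $\phi\in[X,W]$ be killed by $m$. There are finitely many smooth schemes $Y_i$, with finite flat morphisms $f_i:Y_i\to X$, morphisms $v_i:Y_i\to W$ and integers $e_i$, such that for all $u\in H^n(W,\Lambda(n))$
$$w(c)w(d)\,\phi^*u=\sum_i e_i\tr_{f_i}(v_i^*u).$$
\end{proposition}

The idea is that a Chern class of high degree can be moved off a singular locus of small dimension, as in the theory of zero-cycles of Levine and Weibel \cite{LW}. We obtain finite covers by the slicing argument of Kresch and Vistoli \cite{KrV}, in the following form.

Let $P\to X$ be a projective morphism and $A$ a very ample line bundle on $P$. Call a line bundle \emph{good} if it has the form $A^{\oo(d+1)}\oo L'$ with $L'$ globally generated. Every element of $\operatorname{Pic}(P)$ is a difference of two good ones.

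\begin{lemma}\label{slice}
Suppose that $P^\circ\subset P$ is open and smooth over $X$ of pure relative dimension $t$, and that $\dim(P-P^\circ)<t$. Let $L_1,\dots,L_t$ be good line bundles. Then they have sections whose common zero scheme $Y$ lies in $P^\circ$, is smooth over $k$, and is finite and flat over $X$.
\end{lemma}

\begin{proof}
Choose finitely many sections of $A$ which embed $P$, and finitely many sections generating $L_i'$. Their products span a space $V_i$ of sections of $L_i$ which embeds $P$.

Let $C\subset P_{\bar k}$ be an integral subscheme of positive dimension. The sections in $V_i\oo\bar k$ which vanish on $C$ form a subspace of codimension greater than $d$. Indeed, take a section $s$ of $L_i'$ which is nonzero on $C$, and sections $x,y$ of $A$ with $x/y$ nonconstant on $C$. The sections $sx^jy^{d+1-j}$ are then independent on $C$.

Put $Y_0=P$ and let $Y_i\subset Y_{i-1}$ be cut out by a general element of $V_i$. We claim that all fibres of $Y_i\to X$ have dimension at most $t-i$. Assume this for $i-1$. The pairs in $X\times V_i$ for which the new fibre is too large form a closed set. By the previous paragraph, its fibres over $X$ are finite unions of subspaces of codimension greater than $d$. This set therefore does not dominate $V_i$, which proves the claim.

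Each step also lowers the dimension of $Y_i-P^\circ$, and $Y_i\cap P^\circ$ is smooth by Bertini's theorem. Thus $Y=Y_t$ lies in $P^\circ$ and is smooth. It is proper over $X$ with finite fibres, hence finite. It is cut out by a sequence which is regular on each fibre of $P^\circ\to X$, hence flat.
\end{proof}

\begin{proof}[Proof of Proposition \ref{move}]
Put $N=w(c)w(d)$. By (A4), $\phi$ corresponds to a class $\gamma\in H^{2c,c}(\overline X,X\times B)$ killed by $m$. By Proposition \ref{grass}, the image of $N\gamma$ in $H^{2c,c}(\overline X)$ is $g^*h$ for some $g:\overline X\to Gr$.

Let $Fl\to Gr$ be the product of the complete flag varieties, and write $t-c$ for its relative dimension. Choose $\eta\in CH^{t-c}(Fl)$ of degree one on the fibres. Let $\rho:P\to\overline X$ be the pull-back of $Fl$, and let $P^\circ$ and $P_B$ be the preimages of $X\times W$ and $X\times B$. Then $P^\circ$ is smooth over $X$ of relative dimension $t$, and $\dim P_B<t$ by (\ref{codim}).

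The ring $CH^*(Fl)$ is generated by divisors. Hence the image of $N\rho^*\gamma\cup\eta$ in $H^{2t,t}(P)$ is a $\zz_{(l)}$-linear combination of products of first Chern classes of $t$ good line bundles. For the $i$-th product choose $Y_i$ as in Lemma \ref{slice}. The chosen sections refine the product to a class with support in $Y_i$. Since $Y_i$ misses $P_B$, we get a class $cl(Y_i)\in H^{2t,t}(P,P_B)$. We claim that
\begin{equation}\label{rel}
N\rho^*\gamma\cup\eta=\sum_ie_i\,cl(Y_i)\quad\text{in }H^{2t,t}(P,P_B),
\end{equation}
where the $e_i\in\zz_{(l)}$ are the coefficients of the combination.

The two sides have the same image in $H^{2t,t}(P)$, so their difference comes from $H^{2t-1,t}(P_B)$. By the projective bundle formula this group is a sum of groups $H^{2j-1,j}(X\times B)$ with $j\ge c$. These vanish by Lemma \ref{van} and (\ref{codim}). This proves (\ref{rel}).

Now map (\ref{rel}) to \'etale cohomology, where it becomes an identity in the cohomology of $P^\circ$ with supports proper over $X$. Multiply by the pull-back of $u$ and apply the trace of $P^\circ\to X$. Since $\rho_*\eta=1$, the left side gives $N\phi^*u$ by (A4). The right side gives $\sum e_i\tr_{f_i}(v_i^*u)$ by Lemma \ref{trace}(1). Only the classes of the $e_i$ modulo $m$ matter, so we may replace them by integers.
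\end{proof}

\section{Main theorem}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
For $d=0$ this is Theorem \ref{RV}, so let $d\ge1$. Let $\alpha\in H^n(X,\Lambda(n))$.

The field $k$ has an infinite perfect algebraic extension which is a union of finite extensions of degree prime to $l$. If $N_d\alpha$ becomes a symbol over it, then it becomes a symbol over one of these finite extensions $k'$. Transfer along $X_{k'}\to X$ then shows that $[k':k]N_d\alpha$, and hence $N_d\alpha$, is a symbol. We may therefore assume that $k$ is infinite and perfect.

By Lemma \ref{lift}, $\alpha=\phi^*\chi(T)$ with $\phi\in[X,U]$ killed by $m$. By Proposition \ref{small}, $\phi$ comes from an element $\phi_Z\in[X,Z]$ killed by $m$, where $Z\subset U$ is closed of dimension at most $2d+1$. The scheme $Z$ is affine, and we may take it nonempty.

Apply Proposition \ref{model} with $a=2d+1$. We obtain $W\subset\overline W$ with $c=6d+4$ and $\dim B\le2d$, so that (\ref{codim}) holds. We also obtain a torsor $T'$ on $W$ and a morphism $Z\to W$ such that $T$ and $T'$ become isomorphic on $Z$.

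Let $V\to U\times W$ be the finite \'etale scheme of isomorphisms between the pull-backs of $T$ and $T'$. It is smooth, $\chi(T)$ and $\chi(T')$ agree on it, and $Z\to U\times W$ lifts to $V$. Let $\phi_V$ and $\phi_W$ be the images of $\phi_Z$ in $[X,V]$ and $[X,W]$. Then $m\phi_W=0$ and
$$\phi_W^*\chi(T')=\phi_V^*\chi(T')=\phi_V^*\chi(T)=\phi^*\chi(T)=\alpha.$$
By Proposition \ref{move},
$$N_d\,\alpha=\sum_ie_i\tr_{f_i}\chi(v_i^*T')\in S^n(X,m).\qedhere$$
\end{proof}

The proof shows that over an infinite perfect field the cover can be taken smooth.

\begin{proof}[Proof of Theorem \ref{div}]
Let $\alpha=N_d\alpha'$ in $H^n_{et}(X,\qq_l/\zz_l(n))$. The class $\alpha'$ comes from $H^n(X,\mu_m^{\oo n})$ for some $m$, so $\alpha$ is the image of a symbol by Theorem \ref{main}.

For the second assertion consider the exact sequence
$${\bf H}^n_{et}(X,\qq(n))\to H^n_{et}(X,\qq_l/\zz_l(n))\to{\bf H}^{n+1}_{et}(X,\zz_{(l)}(n)).$$
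If the last group is torsion free, then the first map is onto and the middle group is divisible.
\end{proof}

For function fields, Theorem \ref{main} says that the symbols supplied by the norm residue theorem can be chosen with unramified entries.

\begin{cor}
Let $X$ be a smooth projective connected variety of dimension $d$ with function field $K$, and let $\alpha\in H^n(X,\Lambda(n))$. Then the restriction of $N_d\alpha$ to $K$ is the image of a sum of norms
$$\sum_i N_{L_i/K}\{a_{i1},\dots,a_{in}\}\in K^M_n(K),$$
where $v(a_{ij})$ is divisible by $m$ for every valuation $v$ of $L_i$ trivial on $k$.
\end{cor}

\begin{proof}
Write $N_d\alpha$ as a symbol defined by $Y\to X$. Take for the $L_i$ the function fields of the components of $Y$, repeated according to multiplicity. Every such valuation has a centre on $Y$, and a $\mu_m$-torsor over a local ring is given by a unit.
\end{proof}

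\begin{cor}
Let $X$ be a smooth quasi-projective complex variety such that $H^{n+1}(X(\cc),\zz)$ has no $l$-torsion. Then every element of $H^n_{et}(X,\qq_l/\zz_l(n))$ is the image of a symbol.
\end{cor}

\begin{proof}
The hypothesis says that this group is divisible.
\end{proof}

Singular affine schemes are handled by the method of Hoobler \cite{Ho}.

\begin{cor}
Let $X$ be any affine scheme of finite type and of dimension $d$ over $k$. Then $N_{2d+1}\cdot H^n(X,\Lambda(n))\subset S^n(X,m)$.
\end{cor}

\begin{proof}
As before we may assume that $k$ is infinite and perfect. By Lemma \ref{proj} every class comes from a closed subscheme $X'\subset\af^{2d+1}$. By Gabber's theorem \cite{Ga}, $X'$ has the same cohomology as the henselization of $\af^{2d+1}$ along it. So the class extends to an affine \'etale neighbourhood of $X'$. Apply Theorem \ref{main} to this neighbourhood and pull the symbol back to $X$.
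\end{proof}

\section{Milnor operations and classes which are not symbols}\label{s7}

In this section $k=\cc$, and we prove Theorem \ref{neg}. We trivialize the roots of unity, identify \'etale with singular cohomology, and write $H^*(-)$ for cohomology with coefficients $\zz/l$. The use of Steenrod operations to obstruct push-forwards is due to Atiyah and Hirzebruch \cite{AH}. See Benoist and Ottem \cite{BO} for an application close to ours.

Let $Q_i$ be the topological Milnor operations \cite{Mi2}. They are stable derivations of degree $2l^i-1$, and $Q_0$ is the Bockstein. Having odd degree, they kill reductions of integral classes of degree two, and they kill Thom classes of complex vector bundles. By the latter property they commute with proper push-forward between complex manifolds. For $u$ of degree one, $Q_iu=(Q_0u)^{l^i}$.

For $s\ge0$ consider the following condition on a class $x$ in the cohomology of a space:
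\begin{equation}\tag{$*_s$}
Q_{n+s}\,x\in\im Q_s+\dots+\im Q_{n+s-1}.
\end{equation}
It defines a subgroup. It is preserved by pull-back, and by proper push-forward between complex manifolds.

\begin{lemma}\label{obs}
Let $X$ be a smooth complex variety.
\begin{enumerate}
\item Every element of $S^n(X,l)$ satisfies $(*_0)$.
\item Suppose that the image of $\alpha\in H^n(X)$ in $H^n(X,\qq_l/\zz_l)$ is a sum of images of symbols. Then $Q_0\alpha$ satisfies $(*_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_1,\dots,u_n$ be classes of degree one on some space, and put $y_j=Q_0u_j$. The product of $t-\sum a_jy_j$ over all $(a_j)\in(\zz/l)^n$ is Dickson's additive polynomial
$$t^{l^n}-\sum_{i<n}d_it^{l^i},\qquad d_i\in(\zz/l)[y_1,\dots,y_n].$$
It vanishes at each $y_j$. So the derivation $Q_{n+s}-\sum_{i<n}d_i^{l^s}Q_{i+s}$ kills each $u_j$. It also kills reductions of integral classes of degree two. If $z$ is a polynomial in the $u_j$ and such reductions, then
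$$Q_{n+s}z=\sum_{i<n}d_i^{l^s}Q_{i+s}z=\sum_{i<n}Q_{i+s}(d_i^{l^s}z).$$
Thus $z$ satisfies $(*_s)$ for every $s$.

By Lemma \ref{trace}(2), a symbol is a sum of proper push-forwards of products $\chi_1\cup\dots\cup\chi_n$ from smooth varieties. This proves (1).

For (2), apply the connecting map to $H^{n+1}(X,\zz)$ and reduce modulo $l$. The image of $\alpha$ is sent to $Q_0\alpha$. The image of a product $\chi_1\cup\dots\cup\chi_n$ of classes modulo $m$ is sent to
$$\sum_j\pm x_j\prod_{i\ne j}u_i,$$
where $u_i$ is the reduction of $\chi_i$, and $x_j$ is the reduction of the integral Bockstein of $\chi_j$. This class satisfies $(*_1)$, and so do its push-forwards.
\end{proof}

The universal class violates these conditions. Let $E_n=K(\zz/l,n)$, with fundamental class $\iota_n$.

\begin{lemma}\label{EM}
For $n\ge2$ the class $\iota_n$ does not satisfy $(*_0)$. For $n\ge3$ the class $Q_0\iota_n$ does not satisfy $(*_1)$.
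\end{lemma}

\begin{proof}
The cohomology suspension $\tilde H^*(E_{j+1})\to\tilde H^{*-1}(E_j)$ sends $\iota_{j+1}$ to $\iota_j$ and commutes with the $Q_i$ up to sign. Its image consists of primitive elements \cite[Chapter VIII]{Wh}. The space $\Pi$ of primitives in $H^*(E_1)$ has the basis $u=\iota_1$ and $p_j=(Q_0u)^{l^j}$ for $j\ge0$. Here $Q_iu=p_i$ and $Q_ip_j=0$.

Let $n\ge2$. Iterated suspension would turn $(*_0)$ for $\iota_n$ into $p_n\in\sum_{i<n}Q_i\Pi$. This is false, since the right side is spanned by $p_0,\dots,p_{n-1}$.

Let $n\ge3$. Suspend down to $E_2$ and pull back along the cup product map $E_1\times E_1\to E_2$. This map is additive in each variable up to homotopy, so it takes primitive classes into $\Pi\oo\Pi$. Condition $(*_1)$ for $Q_0\iota_n$ would give
$$Q_{n+1}Q_0(u\oo u)\in\sum_{i=1}^nQ_i(\Pi\oo\Pi)\subset\sum_{i=1}^n(p_i\oo\Pi+\Pi\oo p_i).$$
This is false, since the left side is $\pm(p_0\oo p_{n+1}-p_{n+1}\oo p_0)$.
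\end{proof}

\begin{lemma}\label{realize}
Let $K$ be a finite simplicial complex and $\kappa\in H^n(K)$. There are a smooth affine complex variety $X$, a class $\alpha\in H^n(X)$ and a continuous map $K\to X(\cc)$ along which $\alpha$ pulls back to $\kappa$.
\end{lemma}

\begin{proof}
Embed $K$ in the standard simplex of ${\bf R}^v$, and let $K_\cc\subset\af^v$ be the union of the complex affine spans of its simplices. These spans are contractible and intersect in the same pattern as the simplices. So $K\to K_\cc(\cc)$ is an isomorphism on cohomology. By Gabber's theorem \cite{Ga}, the class corresponding to $\kappa$ extends to an affine \'etale neighbourhood $X$ of $K_\cc$ in $\af^v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{neg}]
The space $E_n$ has a model with finitely many cells in each dimension. Choose a finite complex $K$ and a map $K\to E_n$ which is an isomorphism on cohomology in all degrees occurring in Lemma \ref{EM}. Apply Lemma \ref{realize} to the pull-back of $\iota_n$. The resulting class $\alpha$ violates $(*_0)$ if $n\ge2$, and $Q_0\alpha$ violates $(*_1)$ if $n\ge3$. By Lemma \ref{obs} this proves (2), and it proves (1) except for the dimension.

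Put $e=2l^n+n-1$, the degree of $Q_n\alpha$. Since $X$ is affine and $Q_n\alpha\ne0$, we have $\dim X\ge e$. Let $X'$ be a general linear section of $X$ of dimension $e$. By the Lefschetz theorem for smooth quasi-projective varieties \cite[II.1.2]{GM}, the map $H^j(X)\to H^j(X')$ is bijective for $j<e$ and injective for $j=e$. A relation $(*_0)$ for $\alpha$ on $X'$ would therefore lift to $X$. So the restriction of $\alpha$ to $X'$ is not a symbol.
\end{proof}

\appendix
\section{Motivic cohomology of singular schemes}\label{A}

Let $k$ be perfect and $E\in SH(k)$. Let $f:Z\to\Spec k$ be separated of finite type, and let $Z'\subset Z$ be closed, with open complement $j:Z-Z'\to Z$. Put
$$E^p(Z,Z')=\Hom_{SH(Z)}({\bf 1},j_!j^*f^*E[p]),\qquad E^p(Z)=E^p(Z,\emptyset).$$
These groups are contravariant in $(Z,Z')$ and fit into long exact sequences of pairs. They are exact in $E$ and commute with filtered colimits in $E$. For smooth $Z$ they are the usual groups. We write $H^{p,i}$ for $E^p$ when $E=\Sigma^{0,i}H\zz_{(l)}$.

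We use the following facts. The first is proved in \cite{Ci}. The others come from \cite[\S\S5, 8, 9]{CD}, where modules over $H\zz_{(l)}$ are identified with cdh-motives, and the \'etale realization is shown to commute with the six operations.

\begin{enumerate}
\item[(A1)] There is a natural isomorphism $KGL^0(Z)=KH_0(Z)$, where $KH$ is homotopy invariant K-theory.
\item[(A2)] One has $H^{p,i}(Z)=\Hom_{DM(k)}(M(Z),\zz(i)[p])\oo\zz_{(l)}$, where $M(Z)$ is an effective motive. In particular this group vanishes for $i<0$. The theory has products and Chern classes, and it satisfies the projective bundle formula.
\item[(A3)] There are natural maps $H^{p,i}(Z,Z')\to H^p(Z,j_!\Lambda(i))$, compatible with products, supports and Chern classes.
\item[(A4)] Let $\overline W$ be projective, and let $W=\overline W-B$ be smooth of pure dimension $c$ with structure map $g$. Then $M(W)=g_!g^*\zz(c)[2c]$ after localization at $l$. Hence for smooth $X$
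$$\Hom(M(X),M(W))\oo\zz_{(l)}=H^{2c,c}(X\times\overline W,X\times B).$$
If $\phi$ corresponds to $\gamma$, and $\bar\gamma$ is the \'etale image of $\gamma$, then $\phi^*u=\Tr(\bar\gamma\cup u)$ for $u\in H^*(W,\Lambda(*))$. Here $\Tr$ is the trace of the smooth morphism $X\times W\to X$.
\end{enumerate}

\begin{lemma}\label{van}
Let $E$ be one of the spectra $F_j$, $H_j$ of Section \ref{s4}. If $X$ is smooth and $Z$ is projective, then $E^p(X\times Z)=0$ for $p+j>\dim X+\dim Z$.
\end{lemma}

\begin{proof}
The spectra $f_0KGL$ and $H\zz$ are very effective (see \cite{Ba}). Hence $E$ is $j$-connective for Morel's homotopy t-structure.

By base change $E^p(X\times Z)=\Hom(\Sigma^\infty X_+,f_!f^*E[p])$, where $f:Z\to\Spec k$. Stratify $Z$ by smooth connected varieties $V$ with trivial tangent bundle. By localization and purity, $f_!f^*E$ is a finite extension of the spectra $\Sigma^{-2v,-v}V_+\wedge E$, where $v=\dim V$. By Morel's connectivity theorem \cite{Mo} it is $(j-\dim Z)$-connective. The lemma follows because the Nisnevich cohomological dimension of $X$ is at most $\dim X$.
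\end{proof}

\section{Transfers}\label{B}

For a finite flat morphism $f:Y\to X$, the transfer $\tr_f$ is induced by a morphism of sheaves $f_*\Lambda\to\Lambda$ \cite[XVII, 6.2]{SGA4}. On the stalk at a geometric point, this morphism sends $(a_y)$ to $\sum e_ya_y$, where $e_y$ is the length of the fibre at $y$. Transfers are compatible with composition and base change. For a finite extension $k'/k$, the composite of restriction to $X_{k'}$ and transfer is multiplication by $[k':k]$.

\begin{lemma}\label{trace}
\begin{enumerate}
\item Let $p:P\to X$ be separated and smooth of pure relative dimension $t$. Let $Y\subset P$ be the zero scheme of sections of $t$ line bundles, and assume that $f:Y\to X$ is finite. Let $cl(Y)\in H^{2t}_Y(P,\Lambda(t))$ be the product of the first Chern classes, refined by these sections. Then $\Tr_p(cl(Y)\cup u)=\tr_f(u|_Y)$ for all $u\in H^*(P,\Lambda(*))$.
\item Let $X$ be a smooth complex variety and let $f:Y\to X$ be finite and flat. Let $g_i:Y_i\to X$ be resolutions of the irreducible components of $Y$, and let $e_i$ be their multiplicities. Then $\tr_f(u)=\sum e_i\,g_{i*}(u|_{Y_i})$.
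\end{enumerate}
\end{lemma}

\begin{proof}
In each case both sides are induced by morphisms of sheaves $f_*\Lambda\to\Lambda$.

In (1) the morphism on the left is $f_*\Lambda\to Rp_!\Lambda(t)[2t]\to\Lambda$. It commutes with base change, so we may assume that $X$ is a geometric point. The assertion is then that the local intersection number of $t$ divisors meeting properly on a smooth $t$-fold is the length of their intersection.

In (2) the morphism on the right is $f_*\Lambda\to\bigoplus Rg_{i*}\Lambda\to\Lambda$. It agrees with the transfer over a dense open subset of $X$ on which the reduced components of $Y$ are disjoint and \'etale. This suffices, because the constant sheaf has no nonzero sections with nowhere dense support.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} A. Altman, S. Kleiman, Bertini theorems for hypersurface sections containing a subscheme, Comm. Algebra 7 (1979).
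\bibitem{SGA4} M. Artin, A. Grothendieck, J.-L. Verdier, Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA 4), Lecture Notes in Math. 269, 270, 305.
\bibitem{AH} M. Atiyah, F. Hirzebruch, Analytic cycles on complex manifolds, Topology 1 (1962).
\bibitem{Au} A. Auel, Remarks on the Milnor conjecture over schemes, arXiv:1109.3294.
\bibitem{Ba} T. Bachmann, The generalized slices of Hermitian K-theory, J. Topology 10 (2017).
\bibitem{BO} O. Benoist, J. C. Ottem, Two coniveau filtrations, Duke Math. J. 170 (2021).
\bibitem{BT} F. Bogomolov, Yu. Tschinkel, Universal spaces for unramified Galois cohomology, arXiv:1408.0392.
\bibitem{Bo} T. Bouis, Weibel vanishing and the projective bundle formula for mixed characteristic motivic cohomology, arXiv:2507.16501.
\bibitem{Ci} D.-C. Cisinski, Descente par \'eclatements en K-th\'eorie invariante par homotopie, Ann. of Math. 177 (2013).
\bibitem{CD} D.-C. Cisinski, F. D\'eglise, Integral mixed motives in equal characteristic, Doc. Math., Extra Volume Merkurjev (2015).
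\bibitem{FV} E. Friedlander, V. Voevodsky, Bivariant cycle cohomology, in: Cycles, transfers, and motivic homology theories, Ann. of Math. Studies 143 (2000).
\bibitem{Ga} O. Gabber, Affine analog of the proper base change theorem, Israel J. Math. 87 (1994).
\bibitem{GL} T. Geisser, M. Levine, The Bloch--Kato conjecture and a theorem of Suslin--Voevodsky, J. reine angew. Math. 530 (2001).
\bibitem{GM} M. Goresky, R. MacPherson, Stratified Morse theory, Springer, 1988.
\bibitem{Ho} R. Hoobler, The Merkurjev--Suslin theorem for any semi-local ring, J. Pure Appl. Algebra 207 (2006).
\bibitem{Ka1} B. Kahn, The decomposable part of motivic cohomology and bijectivity of the norm residue homomorphism, Contemp. Math. 126 (1992).
\bibitem{Ka2} B. Kahn, An $l$-adic norm residue epimorphism theorem, arXiv:2409.10248.
\bibitem{Ke} M. Kerz, The Gersten conjecture for Milnor K-theory, Invent. Math. 175 (2009).
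\bibitem{KV} J. Koll\'ar, C. Voisin, Flat pushforwards of Chern classes and the smoothability of cycles below the middle dimension, Ann. of Math. 200 (2024).
\bibitem{KrV} A. Kresch, A. Vistoli, On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map, Bull. London Math. Soc. 36 (2004).
\bibitem{Le} M. Levine, The homotopy coniveau tower, J. Topology 1 (2008).
\bibitem{LW} M. Levine, C. Weibel, Zero cycles and complete intersections on singular varieties, J. reine angew. Math. 359 (1985).
\bibitem{LM} M. L\"uders, M. Morrow, Milnor K-theory of $p$-adic rings, arXiv:2101.01092.
\bibitem{MVW} C. Mazza, V. Voevodsky, C. Weibel, Lecture notes on motivic cohomology, Clay Math. Monographs 2 (2006).
\bibitem{Mi2} J. Milnor, The Steenrod algebra and its dual, Ann. of Math. 67 (1958).
\bibitem{Mi1} J. Milnor, Algebraic K-theory and quadratic forms, Invent. Math. 9 (1970).
\bibitem{Mo} F. Morel, The stable $\af^1$-connectivity theorems, K-Theory 35 (2005).
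\bibitem{Ri} J. Riou, Algebraic K-theory, $\af^1$-homotopy and Riemann--Roch theorems, J. Topology 3 (2010).
\bibitem{So} C. Soul\'e, Op\'erations en K-th\'eorie alg\'ebrique, Canad. J. Math. 37 (1985).
\bibitem{SV} A. Suslin, V. Voevodsky, Bloch--Kato conjecture and motivic cohomology with finite coefficients, in: The arithmetic and geometry of algebraic cycles, Kluwer, 2000.
\bibitem{TT} R. Thomason, T. Trobaugh, Higher algebraic K-theory of schemes and of derived categories, in: The Grothendieck Festschrift III, Birkh\"auser, 1990.
\bibitem{V1} V. Voevodsky, On 2-torsion in motivic cohomology, arXiv:math/0107110.
\bibitem{V2} V. Voevodsky, On motivic cohomology with $\zz/l$-coefficients, Ann. of Math. 174 (2011).
\bibitem{We} C. Weibel, Homotopy algebraic K-theory, Contemp. Math. 83 (1989).
\bibitem{Wh} G. W. Whitehead, Elements of homotopy theory, Springer, 1978.
\end{thebibliography}

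\end{document}
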